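\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dif}{\,\mathrm{d}}

\begin{document}

\title[Variational estimates for reversible Markov chains]{Variational estimates for reversible\\ Markov chains in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every metric space of Markov type $p$ has maximal Markov type $p$, which answers a question of Naor, Peres, Schramm, and Sheffield. More is true: a bound for a single quantile of the displacement already implies metric versions of the jump, variational, and Azuma inequalities for martingales.
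\end{abstract}

\maketitle

\section{Introduction}

Let $Z=(Z_t)_{t=0}^\infty$ be a stationary reversible Markov chain on a finite set $\Omega$, and let $f$ map $\Omega$ into a metric space $(X,d)$. We call $Y_t:=f(Z_t)$ a \emph{reversible walk} in $X$ and write $\Delta:=d(Y_0,Y_1)$. Following Ball \cite{Ball}, the space $X$ has \emph{Markov type} $p\in(1,\infty)$ with constant $M\geq1$ if
\begin{equation}\label{eq:type}
\E\, d(Y_0,Y_t)^p\leq M^p\,t\,\E\Delta^p
\end{equation}
for all reversible walks and all $t\in\mathbb{N}$. Ball introduced this property in order to extend Lipschitz maps. Naor, Peres, Schramm, and Sheffield \cite{NPSS} established Markov type $2$ for $L^q$ with $2<q<\infty$, for trees, and for hyperbolic groups. Ohta \cite{Ohta} established it for Alexandrov spaces of nonnegative curvature.

The proofs in \cite{NPSS} rest on a decomposition into a forward and a backward martingale, which goes back to Lyons and Zheng \cite{LZ}. By Doob's inequality they even yield \emph{maximal Markov type},
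\begin{equation}\label{eq:maxtype}
\E\max_{s\leq t} d(Y_0,Y_s)^p\leq M^p\,t\,\E\Delta^p.
\end{equation}
One of the open problems at the end of \cite{NPSS} asks whether Markov type $2$ implies maximal Markov type $2$ in every metric space. In that generality there is no martingale decomposition, and dyadic chaining loses a factor $\log(2t)$ in $M$. The same paper considers \emph{weak Markov type},
\begin{equation}\label{eq:weaktype}
\sup_{u>0}u^p\,\PP\big(d(Y_0,Y_t)>u\big)\leq M^p\,t\,\E\Delta^p,
\end{equation}
and verifies it with $p=2$ for doubling spaces and planar graphs. Ding, Lee, and Peres \cite{DLP} improved this to \eqref{eq:type} by using martingales in auxiliary Banach spaces. We are not aware of an earlier result that passes from \eqref{eq:weaktype} to \eqref{eq:type}, or from \eqref{eq:type} to \eqref{eq:maxtype}, in general metric spaces.

For martingales, Doob's inequality is refined by L\'epingle's variational inequality \cite{Lep} and by the jump inequality of Pisier and Xu \cite{PX} and Bourgain \cite{Bou}. The quantities in these inequalities make sense in any metric space. The \emph{$\varrho$-variation} of $Y$ on a time interval $[i,j]$ is
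\[
V^\varrho[i,j]:=\sup_{i\leq s_0<\dots<s_n\leq j}\Big(\sum_{k=1}^n d(Y_{s_{k-1}},Y_{s_k})^\varrho\Big)^{1/\varrho},
\]
and $V^\infty[i,j]$ is the diameter of $\{Y_s: i\leq s\leq j\}$. The \emph{jump counting function} $N_\lambda[i,j]$ is the largest $n$ for which there are times $i\leq s_1<s_1'\leq s_2<\dots\leq s_n<s_n'\leq j$ with $d(Y_{s_k},Y_{s_k'})>\lambda$ for all $k$. Our main result controls both of them under a hypothesis that is formally weaker than \eqref{eq:weaktype}. We write $\|h\|_q:=(\E|h|^q)^{1/q}$ and $p':=p/(p-1)$.

\begin{theorem}\label{thm:main}
Let $p\in(1,\infty)$ and $K\geq1$. Suppose that every reversible walk in $X$ satisfies
\begin{equation}\label{eq:hyp}
\PP\big(d(Y_0,Y_t)>Kt^{1/p}\|\Delta\|_p\big)\leq\tfrac1{10}\qquad\text{for all }t\in\mathbb{N}.
\end{equation}
Then for every reversible walk in $X$ and every $t\in\mathbb{N}$ we have
\begin{equation}\label{eq:jump}
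\lambda^p\,\E N_\lambda[0,t]\leq 20\cdot4^p K^p\,t\,\E\Delta^p
\end{equation}
for any $\lambda>0$, and
\begin{equation}\label{eq:var}
\big\|V^\varrho[0,t]\big\|_q\leq C_{p,q,\varrho}\,K\,t^{1/\min\{p,q\}}\,\|\Delta\|_q
\end{equation}
for any $\varrho\in(p,\infty]$ and $q\in(0,\infty)$. If $\Delta\leq D$ almost surely, then also
\begin{equation}\label{eq:tail}
\PP\big(V^\varrho[0,t]>uKDt^{1/p}\big)\leq21\exp\big(-c_{p,\varrho}\,u^{p'}\big)
\end{equation}
for any $u>0$, with a constant $c_{p,\varrho}>0$.
\end{theorem}

Each of \eqref{eq:type}, \eqref{eq:maxtype}, and \eqref{eq:weaktype} implies \eqref{eq:hyp} with $K=10^{1/p}M$, while \eqref{eq:var} with $q=p$ and $\varrho=\infty$ contains \eqref{eq:maxtype}. Hence \emph{weak Markov type $p$, Markov type $p$, and maximal Markov type $p$ are the same property}, and the three best constants agree up to a factor that depends only on $p$. For $q>p$ estimate \eqref{eq:var} plays the role of Kahane's inequality. The simple random walk on a long interval of integers shows, by Donsker's theorem, that for $p=2$ neither the range $\varrho>2$ nor the Gaussian decay in \eqref{eq:tail} can be improved.

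The plan of the proof comes from the work of Kova\v{c} and Zorin-Kranich \cite{KZK} on martingale paraproducts, which deals with a process in the Heisenberg group. They cut the path at greedily chosen stopping times, estimate all the localized pieces together, and deduce the variational inequality from the resulting jump inequality. In our setting a chain sampled at such stopping times need not be reversible, so the hypothesis does not apply to it. We therefore shadow the greedy times by random marks, which do preserve reversibility. The intensity of the marks depends on the current state and is found by Brouwer's fixed point theorem. The two families of times are compared as in the classical proof of Ottaviani's inequality. Interpolation is not available either. In its place we localize to level sets of a function on $\Omega$, an idea borrowed from Maz'ya's truncation method for Sobolev inequalities; see \cite{Haj}.

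\subsection{Continuous-time processes}
The constants in Theorem~\ref{thm:main} do not depend on the chain, so one can pass to general state spaces and to continuous time. This gives path regularity at the critical exponent, where Kolmogorov's criterion does not apply.

\begin{corollary}\label{cor:cont}
Let $X$ be a complete separable metric space of Markov type $p$ with constant $M$. Let $(Z_s)_{s\geq0}$ be a stationary reversible Markov process on a standard Borel space, and let $Y_s=f(Z_s)$ for a Borel map $f$ into $X$. Assume that $\E\,d(Y_0,o)^p<\infty$ for some $o\in X$ and that
\[
\calE_0:=\limsup_{s\to0^+}s^{-1}\,\E\,d(Y_0,Y_s)^p<\infty.
\]
Then $Y$ has a c\`adl\`ag modification, and for all $t>0$ and $\varrho\in(p,\infty]$ this modification satisfies
\[
\big\|V^\varrho[0,t]\big\|_p\leq C_{p,\varrho}\,M\,(t\calE_0)^{1/p}.
\]
\end{corollary}

For Euclidean targets, estimates of this kind follow from the Lyons--Zheng decomposition and L\'epingle's inequality. Deuschel, Orenshtein, and Perkowski \cite{DOP} used that approach for rough paths over additive functionals.

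\subsection{Connection with Lipschitz extension}
Ball \cite{Ball} proved that a Lipschitz map from a subset of a space of Markov type $2$ into a Banach space with modulus of convexity of power type $2$ extends to a Lipschitz map on the whole space. Theorem~\ref{thm:main} produces new spaces to which this applies.

\begin{corollary}\label{cor:stab}
Let $1<p\leq q<\infty$ and $L,M\geq1$.
\begin{enumerate}[(a)]
\item\label{it:a} Suppose that for every $u>0$ there is a $1$-Lipschitz map $\phi_u$ from $X$ into some metric space of Markov type $p$ with constant $M$, such that $d(x,y)\geq u$ implies $d(\phi_u(x),\phi_u(y))\geq u/L$. Then $X$ has Markov type $p$ with constant $C_pLM$.
\item\label{it:b} If $X_1,\dots,X_n$ have Markov type $p$ with constant $M$, then their product with the metric $(\sum_i d_i^q)^{1/q}$ has Markov type $p$ with constant $C_{p,q}M$.
\item\label{it:c} If $X$ is separable and has Markov type $p$ with constant $M$, then the Wasserstein space $(\mathcal{P}_q(X),W_q)$ has Markov type $p$ with constant $C_{p,q}M$.
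\end{enumerate}
\end{corollary}

The maps in \eqref{it:a} form a \emph{threshold embedding}. When the target is a $p$-uniformly smooth Banach space, \eqref{it:a} is the main theorem of \cite{DLP}. Part \eqref{it:b} with $X_i=\mathbb{R}$ recovers the Markov type $2$ of $\ell^q$ from \cite{NPSS}. Part \eqref{it:c} was known for $q=p$ and for $X=\mathbb{R}^n$; see Andoni, Naor, and Neiman \cite{ANN} and Zolotov \cite{Zol}. Together with \cite{Ohta} it gives Markov type $2$ for $\mathcal{P}_q(X)$ whenever $q\geq2$ and $X$ is a separable Alexandrov space of nonnegative curvature.

\section{Some auxiliary facts about reversible chains}

This section fixes the notation and collects a few elementary tools. We write $A\lesssim B$ if $A\leq CB$ with a constant $C$ that depends only on $p$, $q$, and $\varrho$.

Let $Q$ be the transition matrix of $Z$ and $\pi$ the law of $Z_0$, so that $\pi(x)Q(x,y)=\pi(y)Q(y,x)$. After discarding null states we have $\pi>0$. Irreducibility is not assumed. The symbols $\PP_x$ and $\E_x$ refer to the chain started at $x$. For $x,y\in\Omega$ we abbreviate $d(x,y):=d(f(x),f(y))$. For a symmetric set $F\subseteq\Omega\times\Omega$ put
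\[
\calE(F):=\E\big[\Delta^p\,\one_F(Z_0,Z_1)\big],\qquad \calE:=\E\Delta^p,\qquad \Gamma(x):=\E_x\Delta^p.
\]
If $F_U$ denotes the set of pairs with at least one entry in $U\subseteq\Omega$, then reversibility gives
\begin{equation}\label{eq:FU}
\calE(F_U)\leq2\,\E\big[\Gamma(Z_0)\one_U(Z_0)\big].
\end{equation}
The exponent $\varrho\in(p,\infty]$ is fixed from now on and we write $V:=V^\varrho$. The variation increases with the interval. By the triangle inequalities in $X$ and in $\ell^\varrho$ it also satisfies $V[i,k]\leq V[i,j]+V[j,k]$.

Two operations preserve reversibility. The first one \emph{slows down} the chain. For $a\colon\Omega\to(0,1]$ the matrix
\begin{equation}\label{eq:slow}
(1-a(x))\one_{x=y}+a(x)Q(x,y)
\end{equation}
is reversible with respect to the probability measure proportional to $\pi/a$. The second one \emph{deletes edges}. For a symmetric set $F$ let $Z^F$ start from $\pi$, propose its steps according to $Q$, and stay in place whenever the proposed step is not in $F$. This chain is reversible with respect to $\pi$, and the $p$-th moment of the step length of $Y^F:=f(Z^F)$ is $\calE(F)$.

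The steps of $Z$ that are not in $F$ cut $\{0,\dots,t\}$ into maximal intervals along which all steps lie in $F$. We call these intervals \emph{blocks} and define the localized quantities
\[
N^F_\lambda[0,t]:=\sum_{\text{blocks }[i,j]}N_\lambda[i,j],\qquad V^F[0,t]:=\max_{\text{blocks }[i,j]}V[i,j].
\]

\begin{lemma}\label{lm:blocks}
The expectation of $N_\lambda^F[0,t]$ is at most the expectation of the jump counting function of $Y^F$ on $[0,t]$.
\end{lemma}

\begin{proof}
Define the blocks of $Z^F$ by cutting at the rejected proposals. Let $r(x):=\sum_{y:(x,y)\notin F}Q(x,y)$. For each of the two chains, the probability that $[i,j]$ is a block on which the chain follows a given path $x_i,\dots,x_j$ is
\[
\pi(x_i)\,r(x_i)^{\one_{i>0}}\,\Big(\prod_{s=i}^{j-1}Q(x_s,x_{s+1})\one_F(x_s,x_{s+1})\Big)\,r(x_j)^{\one_{j<t}}.
\]
For $Z^F$ this is immediate from stationarity. For $Z$ one also uses that
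\[
\sum_{y:(y,x_i)\notin F}\pi(y)Q(y,x_i)=\pi(x_i)r(x_i),
\]
by reversibility and the symmetry of $F$. The sum of the jump counts over the blocks therefore has the same expectation for both chains. For $Y^F$ this sum is at most the jump count on $[0,t]$.
\end{proof}

It will be convenient to use a random time horizon. Given a real number $t_0\geq1$, let $\zeta$ be independent of $Z$ with $\PP(\zeta\geq s)=(1+1/t_0)^{-s}$ for $s=0,1,2,\dots$, so that $\E\zeta=t_0$. Since $\PP(\zeta\geq t)\geq e^{-t/t_0}$, every nonnegative increasing function $\psi$ satisfies
\begin{equation}\label{eq:horizon}
\E\,\psi(V[0,t])\leq e^{t/t_0}\,\E\,\psi(V[0,\zeta]).
\end{equation}
Moreover, $\zeta$ is memoryless. Hence, for any stopping time $\sigma$ of $Z$,
\begin{equation}\label{eq:markov}
\E\big[\psi(V[\sigma,\zeta]);\,\sigma\leq\zeta\big]=\E\big[h_\psi(Z_\sigma);\,\sigma\leq\zeta\big],\qquad h_\psi(x):=\E_x\psi(V[0,\zeta]).
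\end{equation}
We put
\[
h(x):=\E_xV[0,\zeta],\qquad h^*:=\max_{s\leq\zeta}h(Z_s).
\]
As $\Omega$ is finite, $h^*$ is bounded and $V[0,\zeta]$ has moments of all orders. The next lemma is an instance of Garsia's lemma \cite{Gar}.

\begin{lemma}\label{lm:garsia}
For $q\in(1,\infty)$ we have $\|V[0,\zeta]\|_q\leq q\|h^*\|_q+q\,t_0^{1/q}\|\Delta\|_q$.
\end{lemma}

\begin{proof}
Write $W:=V[0,\zeta]$, and let $\Delta^*$ be the largest step length up to time $\zeta$. Then $\E(\Delta^*)^q\leq t_0\E\Delta^q$. For $u>0$ let $\sigma$ be the first $s$ with $V[0,s]>u$. On the event $\{\sigma\leq\zeta\}=\{W>u\}$ we have $W-u\leq\Delta^*+V[\sigma,\zeta]$, so \eqref{eq:markov} gives
\[
\E(W-u)_+\leq\E\big[\Delta^*+h^*;\,W>u\big].
\]
Integration against $q(q-1)u^{q-2}\dif u$ yields $\E W^q\leq q\,\E[(\Delta^*+h^*)W^{q-1}]$. H\"older's inequality finishes the proof.
\end{proof}

\section{A localized jump estimate}

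In this section and the next one we assume \eqref{eq:hyp}. All parts of Theorem~\ref{thm:main} will be derived from the following estimate.

\begin{proposition}\label{prop:jump}
For every symmetric set $F\subseteq\Omega\times\Omega$, every $\lambda>0$, and every $t\in\mathbb{N}$ we have
\[
\lambda^p\,\E N^F_\lambda[0,t]\leq20\cdot4^pK^p\,t\,\calE(F).
\]
\end{proposition}

Let $\xi_0,\xi_1,\dots$ be independent uniform random variables on $[0,1]$, independent of $Z$. Given $\kappa\colon\Omega\to(0,1)$, we say that the time $s$ is \emph{marked} if $\xi_s\leq\kappa(Z_s)$. The first marked time $\tau\geq0$ is almost surely finite. The matrix $G_\kappa(x,y):=\PP_x(Z_\tau=y)$ solves
\begin{equation}\label{eq:resolvent}
G=\kappa I+(1-\kappa)QG,
\end{equation}
where functions on $\Omega$ are identified with diagonal matrices. The row sums of $(1-\kappa)Q$ are smaller than $1$, so the solution is unique and depends continuously on $\kappa$.

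The next lemma shows that a small density of marks is enough to make the next mark likely to be nearby, from \emph{every} starting point.

\begin{lemma}\label{lm:marks}
For every $\lambda>0$ and $\varepsilon\in(0,1/2)$ there is $\kappa\colon\Omega\to[\varepsilon,2/3]$ such that
\begin{equation}\label{eq:near}
g_\kappa(x):=\PP_x\big(d(Y_0,Y_\tau)>\lambda\big)\leq\tfrac13\qquad\text{for all }x\in\Omega
\end{equation}
and
\begin{equation}\label{eq:few}
\sum_{x\in\Omega}\pi(x)\kappa(x)\leq10K^p\calE\lambda^{-p}+8\varepsilon.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:resolvent} we have $g_\kappa=(1-\kappa)g_\kappa^+$, where
\[
g_\kappa^+(x):=\sum_{y:\,d(x,y)>\lambda}(QG_\kappa)(x,y)\in[0,1].
\]
The map
\[
\kappa\mapsto\max\Big\{\varepsilon,\;1-\frac1{3g^+_\kappa}\Big\},
\]
with the convention $1/0=\infty$, sends the cube $[\varepsilon,2/3]^\Omega$ continuously into itself. Let $\kappa$ be a fixed point, which exists by Brouwer's theorem. Then \eqref{eq:near} holds, with equality at every $x$ such that $\kappa(x)>\varepsilon$.

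Put $m:=\pi\kappa/(1-\kappa)$ and $|m|:=\sum_xm(x)$. As $\pi\kappa\leq m$, it is enough to bound $|m|$ by the right-hand side of \eqref{eq:few}. Suppose that this bound fails. The states with $\kappa(x)=\varepsilon$ have total $m$-mass at most $2\varepsilon$, and $|m|>8\varepsilon$, so
\begin{equation}\label{eq:often}
\frac1{|m|}\sum_xm(x)g_\kappa(x)\geq\frac{|m|-2\varepsilon}{3|m|}\geq\frac14.
\end{equation}

We now interpret the left-hand side in terms of another reversible walk. Choose $L\geq\max_x\pi(x)/m(x)$, and let $Q'$ be the matrix \eqref{eq:slow} with $a:=\pi/(Lm)$. Let $Z'$ be the corresponding reversible chain started from $m/|m|$, and let $Y':=f(Z')$. Then
\[
\E\,d(Y_0',Y_1')^p=\frac{\calE}{L|m|}.
\]
Let $T$ be independent of $Z'$ with $\PP(T\geq s)=(1+1/L)^{-s}$, so that $\E T=L$. The matrix $G(x,y):=\PP_x(Z_T'=y)$ satisfies $(L+1)G=I+LQ'G$, which is the same as
\[
(1+La)G=I+La\,QG.
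\]
Since $La=(1-\kappa)/\kappa$, this is equation \eqref{eq:resolvent}. Thus $G=G_\kappa$, and \eqref{eq:often} says that
\[
\PP\big(d(Y_0',Y_T')>\lambda\big)\geq\tfrac14.
\]
On the other hand, $\PP(T>10L)\leq1/10$. For $s\leq10L$ we have
\[
K^ps\,\E\,d(Y_0',Y_1')^p\leq10K^p\calE/|m|<\lambda^p,
\]
so \eqref{eq:hyp} gives $\PP(d(Y_0',Y_s')>\lambda)\leq1/10$. Conditioning on $T$ we obtain $\PP(d(Y_0',Y_T')>\lambda)\leq1/5$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jump}]
By Lemma~\ref{lm:blocks} it suffices to treat $F=\Omega\times\Omega$ for an arbitrary reversible walk. Define the greedy stopping times
\[
T_0:=0,\qquad T_{k+1}:=\min\{s>T_k: d(Y_{T_k},Y_s)>2\lambda\},
\]
with $\min\emptyset=\infty$. If $T_k\leq s<s'<T_{k+1}$, then $d(Y_s,Y_{s'})\leq4\lambda$. Every interval $(s,s']$ with $d(Y_s,Y_{s'})>4\lambda$ therefore contains one of the times $T_k$, and so
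\begin{equation}\label{eq:greedy}
N_{4\lambda}[0,n]\leq\operatorname{card}\{k: T_k\leq n\}.
\end{equation}

Take $\kappa$ from Lemma~\ref{lm:marks}. The event $\{T_1\leq\tau\}$ is determined by $Z_0,\dots,Z_{T_1}$ and $\xi_0,\dots,\xi_{T_1-1}$. On this event, \eqref{eq:near} and the strong Markov property show that $d(Y_{T_1},Y_\tau)\leq\lambda$ with conditional probability at least $2/3$. In that case $d(Y_0,Y_\tau)>\lambda$. A second application of \eqref{eq:near} gives
\[
\tfrac23\,\PP_x(T_1\leq\tau)\leq g_\kappa(x)\leq\tfrac13,
\]
so $\PP_x(\tau<T_1)\geq1/2$ for every $x\in\Omega$.

Call $k$ \emph{good} if $T_k\leq n$ and $[T_k,T_{k+1})$ contains a marked time. By the strong Markov property at $T_k$, the index $k$ is good with probability at least $\PP(T_k\leq n)/2$. The intervals $[T_k,T_{k+1})$ are disjoint, and at most one of those with $T_k\leq n$ is not contained in $[0,n)$. The number of good indices thus exceeds the number of marked times in $[0,n)$ by at most one. Using \eqref{eq:greedy}, stationarity, and \eqref{eq:few}, we get
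\[
\E N_{4\lambda}[0,n]\leq2+2n\sum_x\pi(x)\kappa(x)\leq2+20nK^p\calE\lambda^{-p}+16n\varepsilon.
\]
The jump count is superadditive over adjacent intervals, so for $n=lt$ the left-hand side is at least $l\,\E N_{4\lambda}[0,t]$. Divide by $l$, let $l\to\infty$ and $\varepsilon\to0$, and replace $\lambda$ by $\lambda/4$.
\end{proof}

\section{Proof of the variational and tail inequalities}

The jump inequality \eqref{eq:jump} is the case $F=\Omega\times\Omega$ of Proposition~\ref{prop:jump}. The usual passage from jumps to variation gives the weak type estimate
\begin{equation}\label{eq:weak}
\PP\big(V^F[0,t]>u\big)\leq C_1K^p\,t\,\calE(F)\,u^{-p},\qquad u>0,
\end{equation}
with $C_1$ depending only on $p$ and $\varrho$. Indeed, for $\varrho=\infty$ the event on the left is $\{N_u^F\geq1\}$. For $\varrho<\infty$ we sort the increments by size and find that
\[
(V^F)^\varrho\leq\sum_{j\geq1}(2^{1-j}u)^\varrho N^F_{2^{-j}u}\qquad\text{on }\{N_u^F=0\}.
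\]
Hence
\[
\PP(V^F>u)\leq\E N_u^F+2^\varrho\sum_{j\geq1}2^{-j\varrho}\,\E N^F_{2^{-j}u},
\]
and Proposition~\ref{prop:jump} bounds the series by a convergent geometric one because $\varrho>p$. The right-hand side of \eqref{eq:weak} is linear in $t$. The estimate therefore also holds for $V^F[0,\zeta]$, with $t_0$ in place of $t$.

The freedom to choose $F$ turns \eqref{eq:weak} into a strong type estimate, which we state in the form of a Rosenthal inequality.

\begin{proposition}\label{prop:rosenthal}
For $q\in[p,\infty)$ and $t\in\mathbb{N}$ we have
\[
\|V[0,t]\|_q\lesssim Kt^{1/p}\big\|\Gamma(Z_0)^{1/p}\big\|_q+t^{1/q}\|\Delta\|_q.
\]
\end{proposition}

\begin{proof}
Take $t_0=t$. By \eqref{eq:horizon} and Lemma~\ref{lm:garsia} it is enough to show that
\begin{equation}\label{eq:hstar}
\|h^*\|_q\lesssim Kt^{1/p}\big\|\Gamma(Z_0)^{1/p}\big\|_q.
\end{equation}
Let $A:=(8q')^{1/(q-1)}>1$. For $R>0$ put
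\begin{gather*}
U_R:=\{x\in\Omega: R/2<h(x)\leq AR\},\\
\sigma:=\min\{s: h(Z_s)>R\},\qquad\theta:=\min\{s\geq\sigma: Z_s\notin U_R\},
\end{gather*}
and $B:=\{\sigma\leq\zeta\}=\{h^*>R\}$. On $B$ every step between the times $\sigma$ and $\min\{\theta,\zeta\}$ starts in $U_R$. The variation of this piece is thus at most $W:=V^{F_{U_R}}[0,\zeta]$. Applying \eqref{eq:markov} at $\sigma$, then subadditivity, and then \eqref{eq:markov} at $\theta$, we obtain
\[
R\,\PP(B)\leq\E\big[V[\sigma,\zeta];B\big]\leq\E[W;B]+\E\big[h(Z_\theta);\theta\leq\zeta\big].
\]
On $\{\theta\leq\zeta\}\subseteq B$ we have either $h(Z_\theta)\leq R/2$ or $AR<h(Z_\theta)\leq h^*$. The last term is therefore at most
\[
\tfrac R2\PP(B)+\E[h^*;h^*>AR].
\]
By \eqref{eq:weak} and \eqref{eq:FU},
\begin{align*}
\E[W;B]&\leq\tfrac R4\PP(B)+\int_{R/4}^\infty\PP(W>u)\dif u\\
&\leq\tfrac R4\PP(B)+C_2K^ptR^{1-p}\,\E\big[\Gamma(Z_0)\one_{U_R}(Z_0)\big],
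\end{align*}
where $C_2$ depends only on $p$ and $\varrho$. Altogether,
\[
\PP(h^*>R)\leq4C_2K^ptR^{-p}\,\E\big[\Gamma(Z_0)\one_{U_R}(Z_0)\big]+4R^{-1}\E[h^*;h^*>AR].
\]
We integrate this against $qR^{q-1}\dif R$. The last term contributes
\[
4q'A^{1-q}\,\E(h^*)^q=\tfrac12\E(h^*)^q,
\]
which is finite and can be absorbed. A state $x$ lies in $U_R$ only if $h(x)/A\leq R<2h(x)$, and therefore
\[
\int_0^\infty R^{q-p-1}\one_{U_R}(x)\dif R\leq(2h(x))^{q-p}\log(2A).
\]
Since $h(Z_0)\leq h^*$, H\"older's inequality gives
\[
\E(h^*)^q\lesssim K^pt\,\E\big[\Gamma(Z_0)(h^*)^{q-p}\big]\leq K^pt\,\big\|\Gamma(Z_0)^{1/p}\big\|_q^p\,\|h^*\|_q^{q-p},
\]
and \eqref{eq:hstar} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to prove \eqref{eq:var} and \eqref{eq:tail}. For $q\geq p$ estimate \eqref{eq:var} follows from Proposition~\ref{prop:rosenthal}, because $\|\Gamma(Z_0)^{1/p}\|_q\leq\|\Delta\|_q$ by Jensen's inequality. For $q<p$ we remove the long steps, much as in Gundy's decomposition. Estimate \eqref{eq:weak} with $F=\{(x,y): d(x,y)\leq u/K\}$ gives
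\[
\PP(V[0,t]>u)\leq t\,\PP(K\Delta>u)+C_1t\,u^{-p}\,\E\big[(K\Delta)^p;K\Delta\leq u\big].
\]
Integration against $qu^{q-1}\dif u$ yields $\E V[0,t]^q\lesssim t\,\E(K\Delta)^q$.

We turn to \eqref{eq:tail}. After rescaling the metric we may assume that $D=1$. Let $t_0\geq1$ be arbitrary and put
\[
b:=2e^2,\qquad A:=8b,\qquad\gamma:=cK^{-1}t_0^{-1/p},
\]
where $c\in(0,1]$ is chosen so that $16b^4C_1c^p\leq1/4$. We claim that
\begin{equation}\label{eq:exp}
\E\exp(\gamma V[0,\zeta])\leq21.
\end{equation}
Fix $n\in\mathbb{N}$ and let
\[
H(x):=\E_x\exp\big(\gamma\min\{V[0,\zeta],n\}\big),\qquad H^*:=\max_{s\leq\zeta}H(Z_s).
\]
For $R\geq b$ let $U:=\{x: R/b<H(x)\leq AR\}$. Let $\sigma$ be the first time with $H(Z_\sigma)>R$, and let $B:=\{\sigma\leq\zeta\}=\{H^*>R\}$. Let $\theta$ be the first $s\geq\sigma$ such that $Z_s\notin U$ or $\gamma V[\sigma,s]>1$. Since $\gamma\leq1$ and all steps have length at most $1$, we have $\gamma V[\sigma,\min\{\theta,\zeta\}]\leq2$ on $B$. Two applications of \eqref{eq:markov} give
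\[
R\,\PP(B)\leq e^2\,\PP(B\cap\{\theta>\zeta\})+e^2\,\E\big[H(Z_\theta);\theta\leq\zeta\big].
\]
We split $B$ into three parts.
\begin{itemize}
\item The outcomes with $\theta>\zeta$, or with $\theta\leq\zeta$ and $H(Z_\theta)\leq R/b$, contribute at most $R\,\PP(B)/2$ in total.
\item Those with $\theta\leq\zeta$ and $H(Z_\theta)>AR$ contribute at most $e^2\E[H^*;H^*>AR]$.
\item For the remaining ones $Z_\theta\in U$, so $H(Z_\theta)\leq AR$ and $V^{F_U}[0,\zeta]>1/\gamma$. By \eqref{eq:weak} and \eqref{eq:FU} their probability is at most $2C_1c^p\pi(U)\leq2C_1c^p\,\PP(H^*>R/b)$.
\end{itemize}
Consequently, for $R\geq b$,
\[
\PP(H^*>R)\leq bR^{-1}\E[H^*;H^*>AR]+2bAC_1c^p\,\PP(H^*>R/b).
\]
Integrating against $2R\dif R$ over $[b,\infty)$ we arrive at
\[
\E(H^*)^2\leq b^2+\big(2b/A+2b^3AC_1c^p\big)\E(H^*)^2\leq b^2+\tfrac12\E(H^*)^2.
\]
As $H^*$ is bounded, this gives $\E H(Z_0)\leq\sqrt2\,b<21$. Letting $n\to\infty$ proves \eqref{eq:exp}.

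By \eqref{eq:horizon} and \eqref{eq:exp}, for every $v>0$ and $t_0\geq1$,
\[
\PP(V[0,t]>v)\leq21\exp\big(t/t_0-cvK^{-1}t_0^{-1/p}\big).
\]
Since $V[0,t]\leq t$, we may assume that $v\leq t$. Then $t_0:=(2Kt/(cv))^{p'}\geq1$, and for this choice the exponent equals
\[
-t/t_0=-\big(cv/(2Kt^{1/p})\big)^{p'}.
\]
Taking $v=uKt^{1/p}$ gives \eqref{eq:tail}.
\end{proof}

\section{Continuous-time processes}

\begin{proof}[Proof of Corollary~\ref{cor:cont}]
We first extend \eqref{eq:var} with $q=p$ to a discrete-time stationary reversible chain on a standard Borel space, with stationary law $\pi$ and transition operator $Q$. Suppose that $f$ takes finitely many values. Choose increasing finite $\sigma$-algebras that generate the Borel $\sigma$-algebra and make $f$ measurable. Let $E_n$ be the corresponding conditional expectations on $L^2(\pi)$. The operator $E_nQE_n$ defines a stationary reversible chain on the finitely many atoms of positive measure. Put $A_s:=f^{-1}(y_s)$. The associated walk visits $y_0,\dots,y_t$ at the times $0,\dots,t$ with probability
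\[
\int\one_{A_0}E_nQ\big(\one_{A_1}E_nQ(\cdots E_nQ\one_{A_t})\big)\dif\pi.
\]
Since $E_n\to I$ strongly, this converges to the corresponding probability for the original walk, and \eqref{eq:var} passes to the limit. A general $p$-integrable map $f$ is an $L^p$ limit of finitely valued maps $f_n$, because $X$ is separable. Replacing $f$ by $f_n$ changes $V[0,t]$ and $\Delta$ by at most $2\sum_{s\leq t}d(f(Z_s),f_n(Z_s))$, so the estimate holds for $f$ as well.

Now let $t$ be a dyadic rational. Apply the estimate to the chain $(Z_{k2^{-n}})_{k\geq0}$ and let $n\to\infty$. By monotone convergence, the $\varrho$-variation of $Y$ along the dyadic rationals in $[0,t]$ has $L^p$ norm at most $C_{p,\varrho}M(t\calE_0)^{1/p}$. Taking any finite $\varrho>p$ and using the completeness of $X$, we see that almost surely $Y$ has one-sided limits along the dyadic rationals at every time. The right limits form a c\`adl\`ag process. It is a modification of $Y$, since $\calE_0<\infty$ implies continuity in probability. Its variation on any interval $[0,t]$ is at most the dyadic variation of $Y$ on $[0,t']$ for every dyadic $t'>t$. It remains to let $t'$ decrease to $t$.
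\end{proof}

\section{Threshold embeddings and products}

\begin{proof}[Proof of Corollary~\ref{cor:stab}]
\eqref{it:a} The Markov type inequality for the walk $\phi_u(Y)$ and Chebyshev's inequality give $\PP(d(Y_0,Y_t)>u)\leq(LM/u)^pt\calE$. This is \eqref{eq:weaktype}, so Theorem~\ref{thm:main} applies.

\eqref{it:b} We verify \eqref{eq:hyp} for a walk $Y$ in the product. We may assume that $\calE>0$. Let $\lambda:=(30t\calE)^{1/p}$ and $F:=\{(x,y): d(x,y)\leq\lambda\}$. The chains $Z$ and $Z^F$ can be coupled so that they agree up to time $t$ outside an event of probability at most $t\,\PP(\Delta>\lambda)\leq1/30$.

Slow down $Z^F$ as in \eqref{eq:slow}, with $a:=(1+\Gamma/\calE)^{-1}$. The resulting chain $Z'$ is reversible with respect to the probability measure $\pi':=\pi/(2a)$, and $\pi\leq2\pi'$. We use primes for the quantities attached to $Z'$ and the index $i$ for those computed in $X_i$. Then
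\[
\Delta'\leq\lambda,\qquad\Gamma'\leq a\Gamma\leq\calE.
\]
When $Z'$ starts from $\pi$, the time it needs to carry out $t$ steps of $Z^F$ has mean $t\sum_x\pi(x)/a(x)=2t$. This time exceeds $60t$ with probability at most $1/30$. Therefore
\begin{equation}\label{eq:product}
\PP\big(d(Y_0,Y_t)>u\big)\leq\frac1{15}+\frac2{u^q}\sum_{i=1}^n\E\max_{s\leq60t}d_i(Y'_0,Y'_s)^q,
\end{equation}
where on the right $Z'$ starts from $\pi'$. Minkowski's inequality in $\ell^{q/p}$ gives $\sum_i(\Gamma_i')^{q/p}\leq(\Gamma')^{q/p}\leq\calE^{q/p}$. We also have $\sum_i\E(\Delta_i')^q=\E(\Delta')^q\leq\lambda^{q-p}\calE$. Applying Proposition~\ref{prop:rosenthal} with $\varrho=\infty$ in each $X_i$, we bound the sum in \eqref{eq:product} by a constant times
\[
M^q(t\calE)^{q/p}+t\lambda^{q-p}\calE\lesssim M^q(t\calE)^{q/p}.
\]
For $u=CM(t\calE)^{1/p}$ with $C=C(p,q)$ large enough, the right-hand side of \eqref{eq:product} is thus at most $1/10$.

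\eqref{it:c} We use the lifting argument of Zolotov \cite{Zol}. By approximation we may assume that, for some $n$, each $f(x)$ is the empirical measure of a tuple $\omega(x)\in X^n$. Give $X^n$ the metric $\tilde d:=(n^{-1}\sum_id_i^q)^{1/q}$, for which the symmetric group $S_n$ acts by isometries. Optimal couplings of such measures are given by permutations. We can thus choose $\sigma_{xy}\in S_n$ with $\sigma_{xx}=\mathrm{id}$, $\sigma_{yx}=\sigma_{xy}^{-1}$, and
\[
\tilde d\big(\omega(x),\sigma_{xy}\omega(y)\big)=W_q(f(x),f(y)).
\]
Consider the chain on $\Omega\times S_n$ that moves from $(x,g)$ to $(y,g\sigma_{xy})$ with probability $Q(x,y)$. It is reversible with respect to the product of $\pi$ and the uniform measure. Its image under $(x,g)\mapsto g\,\omega(x)$ is a reversible walk in $X^n$ that has the same step lengths as $Y$, and whose displacements dominate those of $Y$. Part \eqref{it:b} completes the proof.
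\end{proof}

\end{document}
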